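\documentclass{amsart}

\usepackage{amssymb, fullpage, mathrsfs, enumerate, mathtools, hyperref}
\usepackage{cleveref}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\dR}{\mathrm{dR}}

\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}[section]
  \newtheorem{lemma}[theorem]{Lemma}
  \newtheorem{proposition}[theorem]{Proposition}
  \newtheorem{corollary}[theorem]{Corollary}
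\theoremstyle{definition}
  \newtheorem{definition}[theorem]{Definition}
  \newtheorem{notation}[theorem]{Notation}
  \newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
  \newtheorem{remark}[theorem]{Remark}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}

\title{Integral leaves of isoperiodic and Hilbert modular foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 A conjecture of Lam and Litt, extending the Grothendieck--Katz $p$-curvature conjecture to individual solutions of non-linear differential equations, predicts that the algebraic leaves of a foliation can be recognised from the denominators of their Taylor expansions. We prove this conjecture, at every complex point, for the isoperiodic foliation of any stratum of abelian differentials, and for the tautological foliations of Hilbert modular varieties and of all other irreducible quotients of polydiscs. Both cases come from a result on abelian schemes: a line of holomorphic differentials which is horizontal along a formal disc with sufficiently few denominators is pulled back from a constant quotient.
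\end{abstract}

\maketitle

\section{Setup}

 Let $S$ be a smooth complex algebraic variety, and $\cA \to S$ an abelian scheme. We write $\cH = H^1_{\dR}(\cA/S)$, with its Gauss--Manin connection $\nabla$, and $\Fil \subseteq \cH$ for the subbundle of invariant differentials. By a \emph{formal disc} at a point $s \in S(\CC)$ we mean a morphism $\gamma : \Spf \CC[[t]] \to S$ sending the origin to $s$, where $t$ is a finite set of variables. A subbundle of $\cH$ is \emph{horizontal along $\gamma$} if its pullback is stable under $\gamma^*\nabla$.

 \subsection{Period foliations}\label{sect:foliations}

  The foliations we shall study are obtained by fixing the periods of a differential, either exactly or up to a common scalar.

  \begin{definition}\label{def:period}
   A \emph{period foliation} on $S$ is the kernel of a map of vector bundles which has constant rank and is of one of the following two kinds:
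   \begin{enumerate}[(a)]
    \item the map $\nabla \eta : T_S \to \cH$, for a nowhere vanishing section $\eta$ of $\Fil$;
    \item the map $T_S \to \Hom(\cL, \cH/\cL)$ induced by $\nabla$, for a line subbundle $\cL \subseteq \Fil$.
   \end{enumerate}
  \end{definition}

  In a local flat frame, $\eta$ becomes a holomorphic map from $S$ to a vector space, and $\cL$ a map to a projective space. The leaves are locally the fibres of this map. There are two classical sources of examples.

  \subsubsection*{Isoperiodic foliations}

   Let $S$ be a stratum of the moduli space of pairs $(C, \eta)$, where $C$ is a curve of genus $g \ge 2$ and $\eta$ a holomorphic differential with $n$ distinct zeros of prescribed orders. (We add a level structure, so that $S$ is a variety.) Take $\cA$ to be the relative Jacobian. Then (a) gives the \emph{isoperiodic foliation}, also called the absolute period foliation, whose leaves have dimension $n-1$; see \cite{McM14, CDF23}.

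  \subsubsection*{Tautological foliations}

   Let $S = \Gamma \backslash \mathfrak{h}^d$, where $\mathfrak{h}$ is the upper half-plane, $d \ge 2$, and $\Gamma$ is a torsion-free irreducible lattice in $\mathrm{PSL}_2(\RR)^d$. For $\varnothing \ne J \subsetneq \{1, \dots, d\}$, the \emph{tautological foliation} $\sF_J$ is defined by $dz_j = 0$ for $j \in J$.

   By Margulis's arithmeticity theorem, after passing to a subgroup of finite index we may identify $\Gamma$ with an arithmetic subgroup of the norm one group of a quaternion algebra over a totally real field $F$, split at exactly $d$ real places. Choose a CM quadratic extension $E/F$ splitting this algebra. The norm one group is then the special unitary group of a Hermitian plane over $E$, so $S$ carries an abelian scheme $\cA$ with an action of an order in $E$ \cite{Shi63}. We have $\cH = \bigoplus_{\tau : E \to \CC} \cH_\tau$, with each $\cH_\tau$ flat of rank two. If $\tau$ is either of the embeddings above the $j$-th split place, then $\Fil_\tau = \Fil \cap \cH_\tau$ is a line, whose position in a flat frame is a M\"obius function of $z_j$. Thus $\sF_{\{j\}}$ is a period foliation of type (b).

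 \subsection{Integrality}

  Choose \'etale coordinates on $S$ vanishing at $s$, so that a formal disc at $s$ is given by a tuple of power series.

  \begin{definition}
   The disc is \emph{integral} if the coefficients of these series lie in a finitely generated subring $R \subset \CC$. It is \emph{$\omega(p)$-integral} if there is a finitely generated subring $R \subset \CC$ with the following property: for each $m \ge 1$, and all primes $p$ sufficiently large in terms of $m$, the coefficients in degrees $\le mp$ lie in $R \otimes \ZZ_{(p)}$.
  \end{definition}

  By Eisenstein's theorem on algebraic power series, these notions are independent of the coordinates, and are unaffected by \'etale covers. We apply them to the formal leaf of a foliation by parametrising it with a subset of the coordinates. A leaf is \emph{algebraic} if it has the same dimension as its Zariski closure.

  \begin{conjecture}[{Lam--Litt, \cite[Conjecture 2.3.1]{LL25}}]\label{conj}
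   Let $\sF \subseteq T_S$ be an algebraic foliation, and $s \in S(\CC)$. The following are equivalent:
   \begin{enumerate}[(1)]
    \item the leaf of $\sF$ through $s$ is algebraic;
    \item the formal leaf at $s$ is integral;
    \item the formal leaf at $s$ is $\omega(p)$-integral.
   \end{enumerate}
  \end{conjecture}

  Eisenstein's theorem gives (1) $\Rightarrow$ (2), and (2) $\Rightarrow$ (3) is trivial; the content is in (3) $\Rightarrow$ (1).

 \subsection{Relation to earlier work}

  Conjecture \ref{conj} implies the $p$-curvature conjecture, and is open in general. It should be compared with the conjecture of Ekedahl, Shepherd-Barron and Taylor \cite{ESBT99}, which concerns all the leaves of a foliation at once, and so cannot detect sporadic algebraic leaves.

  Building on Katz's work \cite{Kat72}, Lam and Litt prove their conjecture for isomonodromy foliations at initial conditions which are Picard--Fuchs equations, and for Gauss--Manin connections at initial conditions which are cycle classes. Ren \cite{Ren26} treats families of K3 surfaces at initial conditions in the Hodge line. For arbitrary initial conditions, \cite[Theorem 4.1.1]{LL25} deals with the linear equations attached to families of elliptic curves, using the algebraicity theorems of the Chudnovskys, Andr\'e and Bost \cite{CC85, And04, Bos01}. Our overall strategy, which is to extract a condition modulo $p$ on a single fibre and then apply a transcendence argument, is closest to that last result.

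  Bost's criterion for algebraicity of leaves \cite{Bos01} assumes a Liouville property, which fails for leaves uniformised by polydiscs. We shall therefore carry out the transcendence argument on the abelian variety $\cA_s$, and not on the leaf.

\section{Results: statements}

 Our main result holds for any formal disc, which need not be a leaf, or even an immersion.

 \begin{theorem}\label{thm:main}
  Let $\cL \subseteq \Fil$ be a line subbundle, and let $\gamma$ be an $\omega(p)$-integral formal disc at $s \in S(\CC)$ along which $\cL$ is horizontal. Let $q : \cA_s \to B$ be the quotient by the largest abelian subvariety on which the differentials in $\cL_s$ vanish. Then $q$ extends to a homomorphism
  \[ \gamma^*\cA \longrightarrow B \times \Spf \CC[[t]]. \]
  Equivalently, every differential in $q^*H^0(B, \Omega^1)$ remains in $\Fil$ under parallel transport along $\gamma$.
 \end{theorem}

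 The equivalence of the two conclusions is the usual deformation theory of abelian varieties in characteristic zero. Note that $\cL_s \subseteq q^*H^0(B, \Omega^1)$, so $B \ne 0$.

 \begin{remark}
  It matters that $\cL$ has rank one. In the second example of \S\ref{sect:foliations}, each real place at which the quaternion algebra ramifies gives a flat subbundle of $\Fil$ of rank two, although $\cA$ has no constant quotient.
 \end{remark}

 The proof of \cref{thm:main} occupies \S\S\ref{sect:cartier}--\ref{sect:conclusion}, and in \S\ref{sect:genus2} we apply it to an explicit differential equation. We first deduce the cases of Conjecture \ref{conj} announced above.

 \begin{corollary}\label{cor:period}
  Conjecture \ref{conj} holds for every period foliation, at every point. In particular, it holds for the isoperiodic foliation of every stratum of abelian differentials.
 \end{corollary}

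 \begin{proof}
  In case (a) of Definition \ref{def:period}, let $\cL$ be the line spanned by $\eta$. Suppose the formal leaf $\gamma$ at $s$ is $\omega(p)$-integral, and let $q$ and $B$ be as in the theorem. Choose a differential $\beta$ on $B$ such that $q^*\beta$ equals $\eta(s)$ in case (a), or spans $\cL_s$ in case (b).

  The scheme $\underline{\Hom}_S(\cA, B \times S)$ is unramified and locally of finite type over $S$. Let $Z$ be its closed subscheme classifying homomorphisms $q'$ with $q'^*\beta = \eta$, respectively $q'^*\beta \in \cL$. The analytic germ of $Z$ at $q$ embeds in the germ of $S$ at $s$. The periods of $q'^*\beta$ are locally constant, so the points of this germ lie on the local leaf through $s$.

  Conversely, the theorem extends $q$ along $\gamma$, and the pullback of $\beta$ under this extension is the flat section with initial value $q^*\beta$. Hence $\gamma$ factors through $Z$. So the germ of $Z$ has the same dimension as the leaf, and the two germs coincide as sets. Thus the leaf is algebraic.
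 \end{proof}

 \begin{corollary}
  Let $C$ be a curve with simple Jacobian, and $\eta$ a holomorphic differential on $C$ with at least two distinct zeros. Then the isoperiodic leaf through $(C, \eta)$ in its stratum is not $\omega(p)$-integral.
 \end{corollary}

 \begin{proof}
  Here $q$ is an isomorphism. If the leaf were $\omega(p)$-integral, the preceding proof would show that the Jacobian, with its differential, is constant along the leaf, and hence so is the polarisation. This contradicts Torelli's theorem, since the leaf has positive dimension.
 \end{proof}

 \begin{corollary}\label{cor:hilbert}
  Let $S = \Gamma \backslash \mathfrak{h}^d$ be as in \S\ref{sect:foliations}. If one of the coordinates $z_j$ is constant along an $\omega(p)$-integral formal disc $\gamma$, then $\gamma$ is constant. Consequently, no formal leaf of any $\sF_J$ is $\omega(p)$-integral, and Conjecture \ref{conj} holds for $\sF_J$ at every point.
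 \end{corollary}

 \begin{proof}
  We may pass to a finite cover carrying the abelian scheme $\cA$. Let $N \subseteq \cH_s$ be the space of classes which remain in $\Fil$ under parallel transport along $\gamma$; it is stable under $E$. Applying the theorem to $\cL = \Fil_\tau$, for $\tau$ above the $j$-th place, gives a non-zero quotient $B$ with $q^*H^0(B, \Omega^1) \subseteq N$. So $U = E \cdot q^*H^1(B, \QQ)$ is a non-zero $E$-stable sub-Hodge structure of $H^1(\cA_s, \QQ)$, with $U^{1,0} \subseteq N$.

  For every embedding $\sigma$ of $E$ we have $\dim U^{1,0}_\sigma + \dim U^{1,0}_{\bar\sigma} = \dim_E U > 0$. Hence, for each $i$, one of the two embeddings $\sigma$ above the $i$-th split place has $U^{1,0}_\sigma \ne 0$. This space must then be the fibre of the line $\Fil_\sigma$ at $s$. As it lies in $N$, the line $\Fil_\sigma$ is horizontal along $\gamma$, so $z_i$ is constant. This holds for all $i$, so $\gamma$ is constant. The three conditions of the conjecture are therefore all false for $\sF_J$.
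 \end{proof}

\section{Proof of \cref{thm:main}, I: the Cartier operator}\label{sect:cartier}

 \subsection{Differentials which remain holomorphic}

  After shrinking $S$, we choose a basis of $\cH$ which extends a basis of $\Fil$, and whose first member $e$ generates $\cL$. Put $\xi = e(s)$.

  \begin{notation}
   For $v \in \cH_s$, let $\tilde v$ be the flat section of $\gamma^*\cH$ with initial value $v$. Let
   \[ N = \{ v \in \cH_s : \tilde v \in \gamma^* \Fil \} \subseteq \Fil_s. \]
  \end{notation}

  The horizontality of $\cL$ means that
  \begin{equation}\label{eq:horizontal}
   \gamma^* e = u \cdot \tilde\xi, \qquad u \in \CC[[t]], \quad u(0) = 1;
  \end{equation}
  in particular $\xi \in N$. Since $\cH_s$ is finite-dimensional, we can fix an integer $m \ge 1$ such that $N$ is the kernel of
  \[ \kappa : \cH_s \longrightarrow \gamma^*(\cH/\Fil) \bmod (t)^m, \qquad v \longmapsto \tilde v. \]

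  We now enlarge the ring $R$ in the definition of $\omega(p)$-integrality so that $S$, $s$, the \'etale coordinates, $\cA$, the basis of $\cH$ and the map $\kappa$ are all defined over $R$. Inverting one more element, we may suppose that $R$ is smooth over $\ZZ$, and that the kernel and cokernel of $\kappa$ are free. We continue to write $N$ for the kernel; its formation commutes with base change. All the series in \eqref{eq:horizontal} have coefficients in $R \otimes \QQ$.

 \subsection{Reduction modulo \texorpdfstring{$p$}{p}}

  We write $\mathcal{C}$ for the Cartier operator on closed $1$-forms in characteristic $p$. The next proposition is the only place where the integrality of $\gamma$ is used.

  \begin{proposition}\label{prop:cartier}
   For all sufficiently large $p$, and every homomorphism from $R$ to $k = \overline{\FF}_p$, we have $\mathcal{C}(\xi_k) \in N_k$.
  \end{proposition}

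  \begin{proof}
   Take $p > m$ so large that the coefficients of $\gamma$ in degrees $\le mp$ lie in $R \otimes \ZZ_{(p)}$. By smoothness, the map $R \to k$ lifts to the Witt vectors $W = W(k)$, and we extend scalars along this lift. Truncating the series defining $\gamma$ in degree $mp$ gives a $W[[t]]$-valued point $\gamma'$ of $S$. Let $H = \gamma'^*\cH$, a free $W[[t]]$-module with connection, and let $H_0$ be its fibre at $t = 0$. We shall work modulo $(t)^{mp}$ throughout, so there is no need to distinguish between flat sections along $\gamma$ and along $\gamma'$.

   Let $\varphi$ be the Frobenius lift on $W[[t]]$ which raises each variable to the $p$-th power. Since $H$ is the value of the Dieudonn\'e crystal of an abelian scheme, the Verschiebung gives a horizontal map
   \[ V : H \longrightarrow \varphi^* H \]
   whose image modulo $p$ is $\varphi^*\Fil$ \cite{BBM82}. Define $\zeta \in H_0$ by $V(\xi) = \varphi^*\zeta$. The reduction of $\zeta$ modulo $p$ is $\mathcal{C}(\xi_k)$, by \cite[\S 5]{Oda69}. If this reduction is zero there is nothing to prove, so we assume it is not.

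   Both $V(\tilde\xi)$ and $\varphi^*\tilde\zeta$ are flat sections over $W[1/p][[t]]$, with the same initial value, so they are equal. From \eqref{eq:horizontal} we obtain
   \begin{equation}\label{eq:V}
    V(e) \equiv u \cdot \varphi^*\tilde\zeta \pmod{(t)^{mp}}.
   \end{equation}
   By Taylor's formula, $\tilde\zeta$ has integral coefficients in degrees $< p$. Hence $\varphi^*\tilde\zeta$ is integral modulo $(t)^{mp}$; and one of its coordinates is a unit in $W[[t]]/(t)^{mp}$, because $\zeta \not\equiv 0 \bmod p$. The left side of \eqref{eq:V} is integral. Comparing this coordinate on the two sides shows that $u$ is integral modulo $(t)^{mp}$, and it is a unit there since $u(0) = 1$.

   We can therefore divide \eqref{eq:V} by $u$ and reduce modulo $p$, to find that $\varphi^*\tilde\zeta$ lies in $\varphi^*\Fil$ modulo $(p) + (t)^{mp}$. This says that $\tilde\zeta$ lies in $\Fil$ modulo $(p) + (t)^m$. So $\kappa(\zeta) \equiv 0 \bmod p$, as required.
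  \end{proof}

  If $a$ is an invariant vector field on an abelian variety in characteristic $p$, we write $a^{[p]}$ for its $p$-th power as a derivation. For an invariant differential $\xi$ the function $\xi(a)$ is constant, so Cartier's formula reads
  \begin{equation}\label{eq:duality}
   (\mathcal{C}\xi)(a)^p = \xi(a^{[p]}).
  \end{equation}
  Proposition \ref{prop:cartier} thus gives $\xi(a^{[p]}) = 0$ for every tangent vector $a$ annihilating $N$.

\section{Proof of \cref{thm:main}, II: one tangent vector at a time}\label{sect:transc}

 \subsection{Algebraicity criterion: statement}

  We do not know at this stage that all of $N$ is stable under $\mathcal{C}$; we only have information about the single differential $\xi$. The following criterion shows that this is enough.

  \begin{proposition}\label{prop:criterion}
   Let $R \subset \CC$ be a finitely generated ring with fraction field $K$, and $A$ an abelian scheme over $R$. Let $\xi$ be an invariant differential and $a$ an invariant vector field on $A$, with $\xi(a) = 0$. Suppose that, for all sufficiently large $p$, we have $\xi(a^{[p]}) = 0$ on the fibre of $A$ at every point $R \to \overline{\FF}_p$.

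   Then $a$ is tangent to the largest abelian subvariety of $A_K$ on which $\xi$ vanishes.
  \end{proposition}

  The formation of this largest subvariety commutes with extension of $K$, since it is unique and abelian subvarieties are rigid.

  \begin{remark}
   If $K$ is a number field and the hypothesis holds for \emph{every} $a \in \ker \xi$, this is a case of \cite[Theorem 2.3]{Bos01}. The version for a single vector has the shape of W\"ustholz's analytic subgroup theorem \cite{Wus89}. To prove it we differentiate many more times along $a$ than in the other directions of $\ker\xi$; treating one direction differently from the rest is familiar from Baker's method, cf.~\cite{PW88}. The argument is arranged as an interpolation determinant, in the manner of Laurent \cite{Lau91} and of the slope method of \cite{Bos01}.
  \end{remark}

  In this section we prove Proposition \ref{prop:criterion} for $K = \QQ$. We may divide $A$ by the subvariety in question, since the operation $a \mapsto a^{[p]}$ is functorial. So we assume that $\xi$ vanishes on no non-zero abelian subvariety and that $a \ne 0$, and we seek a contradiction. Note that $n = \dim A \ge 2$.

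  \begin{notation}
   Choose a basis $\partial_1 = a, \partial_2, \dots, \partial_{n-1}$ of $\ker \xi$, and $\partial_n \in \Lie A$ with $\xi(\partial_n) = 1$. Let $z_1, \dots, z_n$ be the dual coordinates. Via the logarithm we regard these as formal functions at the origin of $A$, so the $dz_i$ are invariant differentials, and $dz_n = \xi$.

   Let $L$ be the fourth power of a symmetric ample line bundle on $A$; it is very ample, and $H^0(A, L^D)$ is spanned by products of sections of $L$. We introduce two integer parameters $M \ge 2$ and $D$, and put
   \[ T = (M^{n-2} D^n)^{1/(n-1)}, \qquad r = \dim H^0(A, L^D) \ge D^n. \]
   Define the \emph{weight} of a multi-index $\lambda$ by
   \[ w(\lambda) = \lambda_1 + M(\lambda_2 + \lambda_3 + \cdots). \]
   For a section $f$ of $L^D$, let $\ord(f)$ be the least weight of a monomial in its Taylor expansion on the formal hypersurface $z_n = 0$, in any local trivialisation.
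  \end{notation}

  The positive constants $c_0, c_1, c_2$ below depend only on $(A, L)$, and \emph{not} on $M$. We always assume that $D$ is large in terms of $M$, and we allow the constants implicit in $O(\cdot)$ to depend on everything except $D$. Observe that $T/D \ge T^{1/n}$, which tends to infinity with $D$.

 \subsection{A zero estimate}

  The following is a weighted form of Philippon's zero estimate \cite{Phi86} at a single point. We include the proof, which follows the standard pattern (see also \cite[\S\S 2--3]{Fal91}), since the independence of $M$ is essential.

  \begin{lemma}\label{lem:zero}
   Every non-zero $f \in H^0(A, L^D)$ satisfies $\ord(f) \le c_1 T$.
  \end{lemma}

  \begin{proof}
   We work over $\CC$. Let $\delta = (L^n)$ be the degree of $A$, choose $c_0$ with $c_0^{n-1} > 2^n (n-1)!\, \delta$, and put $U = c_0 T$. Suppose that $\ord(f) > nU$.

   For $0 \le i \le n$, let $\cI_i$ be the ideal sheaf generated locally by the derivatives $\partial^\lambda f$, for $\lambda \in \NN^{n-1}$ with $w(\lambda) \le iU$. By Leibniz's rule this does not depend on the trivialisation. Moreover, $\cI_i \otimes L^{2D}$ is generated by global sections. Indeed, for $g \in H^0(A, L^D)$, the product $f(x+y)g(x-y)$ is a section of $L^{2D} \boxtimes L^{2D}$. Trivialising the second factor near $y = 0$, its derivatives $\partial_y^\lambda$ at $y = 0$, for $w(\lambda) \le iU$, are sections of $\cI_i \otimes L^{2D}$; and they generate this sheaf wherever $g \ne 0$.

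   The zero sets of $\cI_0, \dots, \cI_n$ form a decreasing chain of proper closed subsets containing the origin. So two consecutive ones, say those of $\cI_i$ and $\cI_{i+1}$, have the same dimension at the origin, and hence have a common irreducible component $Z \ni 0$. Let $c$ be its codimension, and $\ell$ the length of $\cO_{A,Z}/\cI_i$. B\'ezout's inequality, applied to $c$ general sections of $\cI_i \otimes L^{2D}$, gives
   \begin{equation}\label{eq:bezout}
    \ell \le (2D)^c \delta.
   \end{equation}
   On the other hand, each $\partial^\lambda$ with $w(\lambda) \le U$ maps $\cI_i$ into $\cI_{i+1}$, and thus into the ideal of $Z$.

   Suppose $\dim Z > 0$. Then $\xi$ is non-zero on the smooth locus of $Z$, as otherwise it would vanish on the abelian subvariety generated by $Z$. So $\partial_1, \dots, \partial_{n-1}$ span the normal space to $Z$ at its generic point. All monomials of degree $\le U/M$ in these derivations have weight $\le U$, so every element of $\cI_i$ vanishes to order $> U/M$ along $Z$. Hence $\ell \ge (U/M)^c / c!$. As $U/D \to \infty$, this contradicts \eqref{eq:bezout}.

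   So $Z = \{0\}$. The functionals $h \mapsto \partial^\lambda h(0)$ with $w(\lambda) \le U$ are linearly independent on $\cO_{A,0}$, and they kill $\cI_i$. Their number is at least the volume of the simplex $\{\lambda \in \RR_{\ge 0}^{n-1} : w(\lambda) \le U\}$, so
   \[ \ell \ge \frac{U^{n-1}}{(n-1)!\, M^{n-2}} = \frac{c_0^{n-1} D^n}{(n-1)!} > (2D)^n \delta. \]
   This again contradicts \eqref{eq:bezout}. So we may take $c_1 = n c_0$.
  \end{proof}

  We order $\NN^{n-1}$ by weight, and lexicographically within each weight. The \emph{leading exponent} of a non-zero section is the least exponent occurring in its expansion on $z_n = 0$; it exists by the lemma. Let $\Lambda$ be the set of leading exponents of sections of $L^D$. By Gaussian elimination, $\Lambda$ has exactly $r$ elements.

  \begin{corollary}\label{cor:average}
   We have $\sum_{\lambda \in \Lambda} |\lambda| \ge c_2\, r T$, where $|\lambda|$ denotes the total degree.
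  \end{corollary}

  \begin{proof}
   Let $\varepsilon = \tfrac14 (2c_1)^{2-n}$. The number of $\lambda$ with $w(\lambda) \le c_1 T$ and $\lambda_1 < \varepsilon T$ is at most
   \[ (\varepsilon T + 1)(c_1 T/M + 1)^{n-2} \le 2\varepsilon (2c_1)^{n-2} D^n \le r/2. \]
   So at least half of the elements of $\Lambda$ have $|\lambda| \ge \varepsilon T$.
  \end{proof}

 \subsection{The determinant: upper bound}

  Choose a $\QQ$-basis $X_0, X_1, \dots$ of $H^0(A, L)$ with $X_0(0) \ne 0$, and a basis $f_1, \dots, f_r$ of $H^0(A, L^D)$ consisting of monomials in the $X_i$. Define
  \[ \Delta = \det\Big( \text{coefficient of $z^\lambda$ in } (f_j / X_0^D)\big|_{z_n = 0} \Big)_{\lambda \in \Lambda,\ 1 \le j \le r} \in \QQ. \]
  If we change to a basis with distinct leading exponents, the matrix becomes triangular, with the leading coefficients on the diagonal. This shows that $\Delta \ne 0$. It also shows that $\Delta$ is unchanged by either of the following operations, since neither affects leading terms:
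  \begin{itemize}
   \item multiplying all the series by one power series with constant term $1$;
   \item making a change of variables which alters each $z_i$ only by terms of weight greater than that of $z_i$.
  \end{itemize}

  \begin{lemma}\label{lem:upper}
   We have $\log |\Delta| \le -\frac{c_2}{2n}\, r T \log T + O(rT)$.
  \end{lemma}

  \begin{proof}
   The $X_i$ are represented by entire theta functions $\theta_i$ on $\Lie A_\CC$, satisfying $\log|\theta_i(z)| \le O(1 + \|z\|^2)$, and we may normalise them so that $\theta_0(0) = 1$. Multiplying by $\theta_0^D$, we can compute $\Delta$ from the Taylor coefficients of monomials of degree $D$ in the $\theta_i$. Apply Cauchy's inequality on the polydisc of radius $\rho = (T/D)^{1/2}$. As $D\rho^2 = T$, the entries in row $\lambda$ are at most $e^{O(T)} \rho^{-|\lambda|}$ in absolute value. Hence
   \[ \log|\Delta| \le r \log r + O(rT) - (\log\rho) \sum_{\lambda \in \Lambda} |\lambda|. \]
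   We have $\log r = O(\log T)$ and $\log \rho \ge \frac{1}{2n}\log T$, so Corollary \ref{cor:average} gives the result.
  \end{proof}

 \subsection{The determinant: lower bound}

  To estimate denominators we pass to algebraic coordinates. Choose rational functions $x_1, \dots, x_n$ on $A$, regular at the origin, such that $x_i - z_i$ vanishes to order $> M$ there. The equation $z_n = 0$ can be solved as $x_n = y(x_1, \dots, x_{n-1})$, for a power series $y$ over $\QQ$. On this hypersurface, the passage from $(z_1, \dots, z_{n-1})$ to $(x_1, \dots, x_{n-1})$ is a change of variables of the kind allowed above. So we may compute $\Delta$ from the coefficients of the $x^\lambda$.

  We call a prime $p$ \emph{good} if it has the following properties: $p > 2M$; the variety $A$ has good reduction at $p$; the $x_i$ are coordinates on its formal group over $\ZZ_p$, and the $dz_i$ form a basis of the invariant differentials; the $X_i/X_0$ lie in $\ZZ_p[[x_1, \dots, x_n]]$; and $\xi(a^{[p]}) = 0$ modulo $p$. All but finitely many primes are good, and the set of exceptions does not depend on $D$.

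  \begin{lemma}\label{lem:denominators}
   Let $p$ be good, and $h \in \ZZ_p[[x_1, \dots, x_n]]$. Then the coefficient of $x^\lambda$ in $h(x_1, \dots, x_{n-1}, y)$ has $p$-adic valuation at least $-w(\lambda) / M(p-1)$.
  \end{lemma}

  \begin{proof}
   Write $z_n = \sum_{\mu \in \NN^n} b_\mu x^\mu$. Since $dz_n$ is integral, we have $\mu_i b_\mu \in \ZZ_p$ for every $i$.

   We first use the hypothesis on $a$. By \eqref{eq:duality}, the invariant differential $\mathcal{C}\xi$ kills $a$, so it is an $\FF_p$-linear combination of $dz_2, \dots, dz_n$. The restrictions of these differentials to the $x_1$-axis are divisible by $x_1^M$. As the Cartier operator commutes with restriction, it follows that
   \[ \mathcal{C}\big(\xi|_{x_2 = \dots = x_n = 0}\big) = \sum_{j \ge 1} \big(pj\, b_{(pj, 0, \dots, 0)} \bmod p\big)\, x_1^{j-1}\, dx_1 \]
   is divisible by $x_1^M$. Since $p > M$, we deduce that
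   \begin{equation}\label{eq:axis}
    b_{(pj, 0, \dots, 0)} \in \ZZ_p \qquad \text{for } 1 \le j \le M.
   \end{equation}

   We claim that, whenever $b_\mu \ne 0$,
   \begin{equation}\label{eq:valuation}
    v_p(b_\mu) + \frac{w(\mu) - M}{M(p-1)} \ge 0.
   \end{equation}
   Every monomial in $z_n$ is either $x_n$ or has degree $> M$, so it has weight $\ge M$. This proves the claim if $b_\mu \in \ZZ_p$. Otherwise, let $v_p(b_\mu) = -k < 0$, so that $\mu = p^k \nu$ for some $\nu \in \NN^n$. If $k = 1$, then \eqref{eq:axis} forces $w(\nu) \ge M$, so $w(\mu) \ge pM$, which is what we need. If $k \ge 2$, then $p > 2M$ gives $w(\mu) \ge p^k \ge kpM$, which is again sufficient.

   Now choose $\varpi \in \overline{\QQ}_p$ of valuation $1/M(p-1)$, and substitute $x_1 = \varpi x_1'$ and $x_i = \varpi^M x_i'$ for $i \ge 2$. By \eqref{eq:valuation}, the series $\varpi^{-M} z_n$ has integral coefficients in the new variables, and its linear term is $x_n'$. By the formal implicit function theorem, $\varpi^{-M} y$ has integral coefficients in $x_1', \dots, x_{n-1}'$. So the same is true of $h(x_1, \dots, x_{n-1}, y)$, which is the assertion of the lemma.
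  \end{proof}

  \begin{lemma}\label{lem:lower}
   We have $\log|\Delta| \ge -\frac{c_1}{M}\, rT \log T - O(rT)$.
  \end{lemma}

  \begin{proof}
   At a good prime, Lemmas \ref{lem:zero} and \ref{lem:denominators} show that each entry of the matrix has valuation at least $-c_1 T/M(p-1)$. The entries are rational numbers, so they are $p$-integral once $p - 1 > c_1 T$. At each of the finitely many other primes, $y$ and the $X_i/X_0$ converge on some $p$-adic polydisc, so the entries have valuation at least $-O(D + T) = -O(T)$. Hence
   \[ \log|\Delta| = \sum_p v_p(\Delta) \log p \ge -\frac{c_1 r T}{M} \sum_{p \le c_1 T + 1} \frac{\log p}{p-1} - O(rT). \]
   By Mertens's theorem the last sum is $\log T + O(1)$.
  \end{proof}

  If we fix $M > 2n c_1/c_2$ and let $D \to \infty$, then Lemmas \ref{lem:upper} and \ref{lem:lower} contradict each other. This proves Proposition \ref{prop:criterion} when $K = \QQ$.

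\section{Proof of \cref{thm:main}, III: conclusion}\label{sect:conclusion}

 It remains to extend Proposition \ref{prop:criterion} to general $K$, and to combine it with \S\ref{sect:cartier}.

 \subsection{Number fields}

  Suppose $K$ is a number field, and let $A_1 = \operatorname{Res}_{K/\QQ} A_K$. The projection $\pi : A_{1,K} \to A_K$ identifies $\Lie A_1$ with the $\QQ$-vector space underlying $\Lie A_K$. For almost all $p$, it identifies $\Lie A_1 \bmod p$ with the product of the Lie algebras of the reductions of $A$ at the primes above $p$, compatibly with $p$-th powers.

  So for each $c \in K$, the vector $a$ and the differential $\operatorname{Tr}_{K/\QQ} \circ\, (c\xi)$ on $A_1$ satisfy the hypotheses of the proposition over $\QQ$. Letting $c$ run through a basis of $K$, and taking the identity component of the intersection of the resulting subvarieties, we obtain an abelian subvariety $A_2 \subseteq A_1$ with $a \in \Lie A_2 \subseteq \ker\xi$. The Lie algebra of $\pi(A_{2,K})$ is the $K$-span of $\Lie A_2$, so it contains $a$ and is killed by $\xi$, as required.

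  \begin{remark}
   This step uses the primes of $K$ of all residue degrees, and those of degree one would not suffice. For instance, take $A$ simple with complex multiplication over $K$, and let $a$ and $\xi$ be eigenvectors belonging to different embeddings of the CM field. Then $\xi(a^{[p]})$ vanishes at almost all primes of degree one.
  \end{remark}

 \subsection{Specialisation}

  Now let $K$ be arbitrary, and let $A' \subseteq A_K$ be the largest abelian subvariety on which $\xi$ vanishes. By Poincar\'e reducibility, $A'$ is the sum of the images of the $f \in \End(A_K)$ with $f^*\xi = 0$. After localising $R$, we may suppose that $A'$ and all these endomorphisms extend over $R$, and that $\Lie A$ and $\Lie(A/A')$ are free. Let $P \subset R \otimes \QQ$ be the finite-dimensional $\QQ$-vector space spanned by the coordinates of the $f^*\xi$, for all $f \in \End(A_K)$, and by those of the image of $a$ in $\Lie(A/A')$.

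  \begin{lemma}
   There is a closed point $x$ of $\Spec(R \otimes \QQ)$, with residue field $K_x$, such that $P \to K_x$ is injective and $\End(A_K) \otimes \QQ \to \End(A_x) \otimes \QQ$ is bijective.
  \end{lemma}

  \begin{proof}
   This is a small variation on the specialisation argument of Serre and Noot \cite{Noo95}. Choose a transcendence basis $\tau_1, \dots, \tau_e$ of $K$, and let $K_j = \QQ(\tau_1^{2^j}, \dots, \tau_e^{2^j})$. Consider the space of $K_j$-linear relations among the members of a $\QQ$-basis of $P$. Its dimension is non-increasing in $j$, so its basis in reduced echelon form is eventually independent of $j$. This basis then has entries in $\bigcap_j K_j = \QQ$, so it is empty. Replacing the $\tau_i$ by powers, we may therefore assume that a $\QQ$-basis of $P$ is linearly independent over $\QQ(\tau_1, \dots, \tau_e)$.

   Fix a prime $\ell$. The Galois closure of $K(A[\ell^\infty])$ over $\QQ(\tau_1, \dots, \tau_e)$ is unramified outside a hypersurface, and its Galois group is a compact $\ell$-adic Lie group. By Serre's form of Hilbert's irreducibility theorem \cite[\S 10.6]{Ser97}, the decomposition group at a point of $\QQ^e$ is the whole group, for all points outside a thin set. Take such a point, avoiding a suitable further hypersurface. Then there is a single point $x$ above it, the basis of $P$ remains linearly independent in $K_x$, and the Galois groups of $K$ and $K_x$ have the same image in the automorphisms of $T_\ell A$. The last property gives the assertion on endomorphisms, since over a finitely generated field of characteristic zero, $\End(A) \otimes \QQ_\ell$ is the commutant of the Galois action \cite[Chapter VI]{FW92}.
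  \end{proof}

  For such an $x$, an endomorphism kills $\xi_x$ if and only if it kills $\xi$. So $A'_x$ is the largest abelian subvariety of $A_x$ on which $\xi_x$ vanishes. The hypotheses of Proposition \ref{prop:criterion} pass to $(A_x, \xi_x, a_x)$, so the number field case shows that $a_x \in \Lie A'_x$. As $P \to K_x$ is injective, it follows that $a \in \Lie A'$. This proves the proposition in general.

 \subsection{End of the proof}

  We return to the notation of \S\ref{sect:cartier}. Let $N^\perp \subseteq \Lie \cA_s$ be the annihilator of $N$, and let $a \in N^\perp$ be defined over $R$. We have $\xi(a) = 0$, since $\xi \in N$; and $\xi(a^{[p]}) = 0$ at every point $R \to \overline{\FF}_p$ with $p$ large, by Proposition \ref{prop:cartier} and \eqref{eq:duality}. So Proposition \ref{prop:criterion} shows that $a$ is tangent to $\ker q$. Thus $N^\perp \subseteq \Lie(\ker q)$, and taking annihilators gives
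  \[ q^*H^0(B, \Omega^1) \subseteq N. \]
  By the definition of $N$, this is the conclusion of \cref{thm:main}. \qed

\section{Genus two case}\label{sect:genus2}

 For curves of genus two, the isoperiodic deformations can be written down explicitly. Consider the system
 \begin{equation}\label{eq:ode}
  \frac{du_i}{dt} = \frac12 \sum_{j=1}^5 \frac{1}{u_j} - \frac{1}{u_i} \qquad (1 \le i \le 5),
 \end{equation}
 on the variety $S$ of $5$-tuples of distinct non-zero complex numbers. To $u \in S$ we attach the curve $C_u : y^2 = \prod_i (x - u_i)$, with the holomorphic differential $\eta = x\, dx/y$.

 \begin{corollary}
  If a power series solution $u(t)$ of \eqref{eq:ode} with $u(0) \in S$ is $\omega(p)$-integral, then $\eta$ is the pullback of a differential under a map from $C_{u(0)}$ to an elliptic curve.

  In particular, suppose $u(0) \in \QQ^5$ and the Jacobian of $C_{u(0)}$ is geometrically simple. Then there is an $m$ such that, for infinitely many primes $p$, some coefficient of $u(t)$ in degree $\le mp$ has denominator divisible by $p$.
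 \end{corollary}

 \begin{proof}
  Put $\sigma = \sum_j u_j^{-1}$ and $g(x) = 1 - \tfrac12 \sigma x$, so that \eqref{eq:ode} reads $u_i u_i' = -g(u_i)$. Then
  \[ \frac{\partial \eta}{\partial t} = \Big( \frac{3\sigma}{4} - \frac12 \sum_i \frac{g(u_i)}{x - u_i} \Big) \frac{dx}{y} = d\Big(\frac{g}{y}\Big). \]
  So the class of $\eta$ is flat along $u(t)$, and \cref{thm:main} applies to the relative Jacobian. If $B$ has dimension one, we have the desired map.

  Otherwise the Jacobian is constant along $u(t)$. By the infinitesimal Torelli theorem in genus two, the first-order motion of the branch points $u_1, \dots, u_5, \infty$ is then induced by a vector field on $\mathbf{P}^1$ vanishing at $\infty$. That is, $u_i'(0) = v(u_i(0))$ for a polynomial $v$ of degree $\le 1$. But then, at $t = 0$, the polynomial $x v(x) + g(x)$ has degree $\le 2$, constant term $1$, and five distinct roots, which is impossible.
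 \end{proof}

\begin{thebibliography}{ESBT99}

\bibitem[And04]{And04} Y.~Andr\'e, \emph{Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork}, Geometric aspects of Dwork theory, de Gruyter, 2004, 55--112.

\bibitem[BBM82]{BBM82} P.~Berthelot, L.~Breen and W.~Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, Springer, 1982.

\bibitem[Bos01]{Bos01} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem[CDF23]{CDF23} G.~Calsamiglia, B.~Deroin and S.~Francaviglia, \emph{A transfer principle: from periods to isoperiodic foliations}, Geom. Funct. Anal. \textbf{33} (2023), 57--169.

\bibitem[CC85]{CC85} D.~V.~Chudnovsky and G.~V.~Chudnovsky, \emph{Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations}, Lecture Notes in Math. 1135, Springer, 1985, 52--100.

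\bibitem[ESBT99]{ESBT99} T.~Ekedahl, N.~I.~Shepherd-Barron and R.~Taylor, \emph{A conjecture on the existence of compact leaves of algebraic foliations}, preprint, 1999.

\bibitem[Fal91]{Fal91} G.~Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. \textbf{133} (1991), 549--576.

\bibitem[FW92]{FW92} G.~Faltings, G.~W\"ustholz et al., \emph{Rational points}, 3rd ed., Vieweg, 1992.

\bibitem[Kat72]{Kat72} N.~M.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. \textbf{18} (1972), 1--118.

\bibitem[LL25]{LL25} Y.~H.~J.~Lam and D.~Litt, \emph{Algebraicity and integrality of solutions to differential equations}, arXiv:2501.13175.

\bibitem[Lau91]{Lau91} M.~Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque \textbf{198--200} (1991), 209--230.

\bibitem[McM14]{McM14} C.~T.~McMullen, \emph{Moduli spaces of isoperiodic forms on Riemann surfaces}, Duke Math. J. \textbf{163} (2014), 2271--2323.

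\bibitem[Noo95]{Noo95} R.~Noot, \emph{Abelian varieties---Galois representation and properties of ordinary reduction}, Compositio Math. \textbf{97} (1995), 161--171.

\bibitem[Oda69]{Oda69} T.~Oda, \emph{The first de Rham cohomology group and Dieudonn\'e modules}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{2} (1969), 63--135.

\bibitem[Phi86]{Phi86} P.~Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France \textbf{114} (1986), 355--383.

\bibitem[PW88]{PW88} P.~Philippon and M.~Waldschmidt, \emph{Formes lin\'eaires de logarithmes sur les groupes alg\'ebriques commutatifs}, Illinois J. Math. \textbf{32} (1988), 281--314.

\bibitem[Ren26]{Ren26} F.~Ren, \emph{$K3$ Picard--Fuchs equations with initial conditions in the Hodge line}, arXiv:2611.31120.

\bibitem[Ser97]{Ser97} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

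\bibitem[Shi63]{Shi63} G.~Shimura, \emph{On analytic families of polarized abelian varieties and automorphic functions}, Ann. of Math. \textbf{78} (1963), 149--192.

\bibitem[W\"us89]{Wus89} G.~W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. \textbf{129} (1989), 501--517.

\end{thebibliography}

\end{document}
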